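\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Yau's conjecture for generic non-even integrands]{Yau's conjecture for generic non-even integrands: Infinitely many anisotropic minimal and CMC surfaces}
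\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for an open and dense set of elliptic integrands on a closed $3$-manifold, there are infinitely many closed immersed anisotropic minimal surfaces. The integrands are not assumed to be even, so the volume spectrum is not available. The same holds for every constant value of the anisotropic mean curvature. For generic even integrands and every non-zero value, the surfaces are embedded.
\end{abstract}

\maketitle

\section{Introduction}

Allard \cite{All} conjectured that the Almgren--Pitts theory \cite{P} extends to elliptic integrands. De Philippis and De Rosa \cite{DD} constructed anisotropic minimal and constant mean curvature (CMC) surfaces with at most one singular point in closed $3$-manifolds. With Li \cite{DDL}, they removed that point and treated all dimensions. Related min-max schemes were developed in \cite{DP,DHW,JZ}.

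The next question is how many such surfaces there are. For the area, Yau's conjecture on the existence of infinitely many minimal surfaces was proved for positive Ricci curvature in \cite{MN}, for generic metrics in \cite{IMN}, and in general by Song \cite{So}. De Rosa and Halavati \cite{DH} recently proved an anisotropic Weyl law, with applications to equidistribution. These results rest on the volume spectrum, and hence on one symmetry: the energy does not change when the normal is reversed.

This symmetry is lost when the integrand is not even, that is, when the Wulff shape is not centrally symmetric. The space of Caccioppoli sets is contractible, and it offers no replacement for the volume spectrum. For curves the loss is real, since Katok \cite{Ka} found irreversible Finsler $2$-spheres with only two closed geodesics. The symmetry is also lost when a non-zero mean curvature is prescribed. In that case, even for the area, Zhou's twin bubble conjecture \cite{Z} asks only for a second solution besides the one of \cite{ZZ}. See \cite{Dey,MZ} for partial results.

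Our first main result shows that, for surfaces, the symmetry is generically not needed. We use the $C^\infty$ topology on integrands.

\begin{Theorem}\label{t:one}
Let $M$ be a closed smooth Riemannian $3$-manifold and $c\in\R$. There is an open and dense subset of the space of all smooth elliptic integrands, not necessarily even, with the following property. For each $F$ in this subset there are infinitely many geometrically distinct closed connected immersed surfaces with constant anisotropic mean curvature $c$. Their areas are bounded and their genera tend to infinity.
\end{Theorem}

The case $c=0$ is Yau's conjecture for generic non-even integrands. Our second main result concerns the integrands of \cite{DD}.

\begin{Theorem}\label{t:two}
Let $M$ be a closed smooth Riemannian $3$-manifold. For $F$ in an open and dense subset of the smooth even elliptic integrands, and for every $c\neq0$, there are infinitely many closed connected embedded surfaces with constant anisotropic mean curvature $c$.
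\end{Theorem}

Both theorems follow from Theorem \ref{t:main}, whose hypotheses are explicit. We do not prove them for every integrand, and we do not claim embeddedness in Theorem \ref{t:one}.

\medskip

{\bf Strategy of the proof.} Let $\Sigma$ be a minimal surface for the even part of $F$. Two copies of $\Sigma$ with opposite normals are jointly in equilibrium, but a pressure $P$ pushes them apart or across each other. We balance $P$ by $N\gg1$ anisotropic catenoidal necks. For given positions of the necks we solve the equation up to their horizontal translations, and then we maximize the energy over the positions.

The doubling construction is due to Kapouleas and his collaborators \cite{KY,KM}. CMC doublings in symmetric spaces or with small mean curvature appear in \cite{BP,PS,Maz}. The closest work to ours is that of Chu and Stern \cite{CS}, who double index one minimal surfaces for generic metrics by optimizing a Coulomb energy. We also borrow the matching of Cauchy data from \cite{MP}, and the idea of maximizing over many positions from \cite{AW}. The non-even setting brings two difficulties.
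\begin{itemize}
\item The pressure changes sign. Necks of both signs are needed, and they must avoid the region where the sheets cross. We give each neck a weight in $[0,1]$, so that it can be switched off and on again elsewhere. This shows that at the maximum all necks have comparable size.
\item The two sheets satisfy different elliptic equations, so their distance obeys no maximum principle. We use instead a logarithmic variant of Widman's hole-filling \cite{W}. It bounds the number of necks in a cluster, and a virial identity then excludes collisions.
\end{itemize}

\section{Preliminaries}

\subsection{Integrands}
An \emph{elliptic integrand} is a smooth positive function $F$ on the unit tangent bundle of $M$ whose positively one-homogeneous extension satisfies $D^2_\nu F(x,\nu)>0$ on $\nu^\perp$. Its \emph{even part} is $F^e(x,\nu):=\frac12(F(x,\nu)+F(x,-\nu))$. The anisotropic mean curvature $H_F^{S,\nu}$ of an immersed surface $S$ with unit normal $\nu$ is defined by requiring that the first variation of $\int_SF(x,\nu)$ along $\varphi\nu$ be $\int_SH_F^{S,\nu}\varphi$.

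Let $\Sigma$ be a closed connected embedded $F^e$-minimal surface. It is \emph{nondegenerate} if its Jacobi operator for $F^e$ is invertible on sections of the normal bundle. Minimality means $H_F^{\Sigma,\nu}=H_F^{\Sigma,-\nu}$. Hence, for $c\in C^\infty(M)$, the \emph{pressure}
\[
P:=c-H_F^{\Sigma,\nu}
\]
is a function on $\Sigma$. If $F$ is even, then $P=c|_\Sigma$.

\subsection{Graphs over $\Sigma$}
We use Fermi coordinates $(\xi,z)$, and near a point $y\in\Sigma$ we take normal coordinates $\xi\in T_y\Sigma$. Let $Z$ be the vertical vector field that vanishes on $\Sigma$ and has divergence $c$. Surfaces near $\Sigma$ with $H_F=c$ are the critical points of
\[
\cA(S):=\int_S\big(F(x,\nu)-\langle Z,\nu\rangle\big).
\]
On graphs with upward $(+)$ or downward $(-)$ normal, $\cA$ has the form $\int_\Sigma f_\pm(\xi,v,\nabla v)$. The Euler--Lagrange operators are
\[
\cM_\pm(v)=\mp P+L_\pm v+(\text{terms of order}\ge2),\qquad L_\pm=-\Div(a_\pm\nabla\,\cdot\,)-V_\pm,
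\]
with $a_\pm>0$. The operator $\sS:=L_++L_-$ is twice the Jacobi operator for $F^e$. We set $\sD:=L_+-L_-$. For a pair $u=(u_+,u_-)$ we write
\[
h:=u_+-u_-,\quad m:=\tfrac12(u_++u_-),\quad Q(u):=\sum_\pm\langle L_\pm u_\pm,u_\pm\rangle,
\]
\[
\cA_0(u):=\sum_\pm\int_\Sigma f_\pm(\xi,u_\pm,\nabla u_\pm)=\cA_0(0)-\int_\Sigma Ph+\tfrac12Q(u)+\mathcal R(u).
\]

\begin{Remark}
If $\Sigma$ is one-sided, the labels $\pm$ are defined only locally. Exchanging them replaces $(u_+,u_-)$ by $(-u_-,-u_+)$, so $h$ is a function and $m$ is a section of the normal bundle. All our constructions are invariant under this exchange, and we do not distinguish the two cases.
\end{Remark}

\begin{Lemma}\label{l:Lp}
Let $\Sigma$ be nondegenerate, $1<p<\infty$, and $r>0$ small. If $L_\pm u_\pm\pm r^{-2}h=T_\pm$ and $T_+-T_-=T^0+\Div T^1$, then
\[
r^{-1}\|h\|_{L^p}+\|u\|_{W^{1,p}}\le C_p\big(\|T_++T_-\|_{W^{-1,p}}+r\|T^0\|_{L^p}+\|T^1\|_{L^p}\big).
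\]
\end{Lemma}

\begin{proof}
Adding and subtracting the equations gives $\sS m+\frac12\sD h=T_++T_-$ and
\[
(B+2r^{-2})h=T_+-T_--\sD\sS^{-1}(T_++T_-),\qquad B:=\tfrac12(\sS-\sD\sS^{-1}\sD).
\]
Here $B$ is a self-adjoint classical pseudodifferential operator of order two, with positive principal symbol $2a_+a_-/(a_++a_-)$. Such operators satisfy $\lambda\|v\|_{L^p}+\|v\|_{W^{2,p}}\le C_p\|(B+\lambda)v\|_{L^p}$ for large $\lambda$; see \cite{Se,T}. Duality and interpolation give the bound for $h$. The first equation gives the bound for $m$.
\end{proof}

\subsection{Notation}
For a large integer $N$ we set
\[
\ell:=N^{-1/2},\qquad r:=\ell^{1.01},\qquad\vartheta:=\ell^{0.9},\qquad\Lambda:=\log(r/\ell^2),\qquad h_*:=\Lambda\ell^2 .
\]
The necks will have size $\ell^2$, and the distance between the sheets will be of order $h_*$. A number $A\ge1$ will be fixed in Subsection \ref{ss:size}. The positive constants $C,c_0$ depend neither on $N$ nor on $A$, while $C_A$ may depend on $A$. We always take $N$ large depending on $A$, and $o(1)$ refers to $N\to\infty$. Fix $\gamma\in(0,1)$. We denote by $|\cdot|_k$ the $C^{k,\gamma}$ norm computed after rescaling lengths by $r^{-1}$.

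For $y\in\Sigma$ we define
\[
|\xi|_\pm^2:=a_\pm(y)^{-1}(\xi,\xi),\qquad\alpha_\pm:=\frac1{2\pi\sqrt{\det a_\pm(y)}},\qquad\kappa_y:=\frac1{(\alpha_++\alpha_-)\Lambda}.
\]
Let $D_y^\pm:=\{|\xi|_\pm<r\}$, and let $\sigma_y^\pm$ be the probability measure on $\partial D^\pm_y$ that is a linear image of the uniform measure on a circle. Thus
\[
\Div\big(a_\pm(y)\nabla\,\alpha_\pm\log\max\{|\xi|_\pm,r\}\big)=\sigma_y^\pm .
\]
We fix $d=Cr$ so that $D_y^\pm\subset B_{d/4}(y)$ for all $y$. For a pair $\varphi$ we put $\bar\varphi_\pm:=\int\varphi_\pm\,d\sigma_y^\pm$ and
\[
t_y(\varphi):=\bar\varphi_+-\bar\varphi_-,\qquad m_y(\varphi):=\tfrac12(\bar\varphi_++\bar\varphi_-),\qquad\varphi^\perp_\pm:=\varphi_\pm|_{\partial D_y^\pm}-\bar\varphi_\pm .
\]
We will use the standard inequalities
\begin{equation}\label{e:trace}
\int|\varphi_\pm|\,d\sigma_y^\pm\le C\sqrt\Lambda\,\|\varphi\|_{H^1(\Sigma)},\qquad\|\varphi_\pm^\perp\|_{\dot H^{1/2}}\le C\|\nabla\varphi_\pm\|_{L^2(D_y^\pm)} .
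\end{equation}

\section{The construction}

The main result of the paper is the following.

\begin{Theorem}\label{t:main}
Let $F$ be an elliptic integrand on a $3$-manifold $M$, and let $c\in C^\infty(M)$. Let $\Sigma$ be a closed connected embedded nondegenerate $F^e$-minimal surface, and assume that $P\neq0$ almost everywhere on $\Sigma$. Then for every large $N$ there is a closed connected immersed surface $S_N$ with $H_F=c$ and $\chi(S_N)=2\chi(\Sigma)-2N$.

As $N\to\infty$, the surfaces $S_N$ converge to $2\Sigma$ as varifolds, and the maximum of their curvature tends to infinity. If $F$ is even and $P$ has no zeros, then $S_N$ is embedded.
\end{Theorem}

\begin{proof}[Proof of Theorems \ref{t:one} and \ref{t:two}]
Consider the integrands for which there is a nondegenerate $\Sigma$ such that $0$ is a regular value of $P$. They form an open set, by the implicit function theorem.

To prove density, take any $F$. By \cite[Theorem A]{DDL}, every smooth even elliptic integrand on a closed $3$-manifold has a smooth closed embedded minimal surface. Let $\Sigma$ be a connected one for $F^e$. Multiply $F$ by $1+\varepsilon\zeta$, where $\zeta=z^2$ near $\Sigma$. Then $\Sigma$ stays minimal, and its Jacobi operator changes by $2\varepsilon F^e$. Hence $\Sigma$ is nondegenerate for $\varepsilon$ outside a discrete set. Next add $\varepsilon'\langle X,\nu\rangle$ to $F$, where $X=z\partial_z$ near $\Sigma$. This leaves $F^e$ unchanged and subtracts $\varepsilon'$ from $P$, so Sard's theorem gives density.

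In the even case only the first perturbation is needed, and $P=c$. Theorem \ref{t:main} now applies. Since the curvature of $S_N$ is unbounded, infinitely many of these surfaces are geometrically distinct.
\end{proof}

\subsection{Necks}
The two propositions of this subsection are proved in Section \ref{s:tech}. Fix a smooth nonzero function $\beta\ge0$ on $\Sp$ that depends only on $|\nu_3|$ and vanishes near $\pm e_3$. For a surface $S$ in the chart centered at $y$ we set
\[
\cC_y(S):=\int_S\xi\,\beta(\nu)\in T_y\Sigma,
\]
using the Euclidean structure of the chart. The constraint $\cC_y=0$ fixes the horizontal position of a neck.

\begin{Proposition}\label{p:cat}
For $y\in\Sigma$ there is an immersed annulus $K_y\subset\R^3$, depending smoothly on $y$, which is minimal for $F(y,\cdot)$ and satisfies $\cC_y(K_y)=0$. Its Gauss map is a diffeomorphism onto $\Sp\setminus\{\pm e_3\}$. Its ends, with upward and downward normal respectively, are graphs of functions
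\begin{equation}\label{e:ends}
k_\pm(\xi)=\pm\alpha_\pm\log|\xi|_\pm+b_\pm+O\big(|\xi|^{-1}\log|\xi|\big),
\end{equation}
with the corresponding estimates for derivatives. For every real $\tau\ne0$, the surface $\tau K_y$ with the same normal is minimal. If $F$ is even, then $K_y$ is embedded.
\end{Proposition}

Consider data $\varphi_\pm$ on $\partial D_y^\pm$. With $t=t_y(\varphi)$, assume
\begin{equation}\label{e:data}
(3A)^{-1}\le|t|/h_*\le3A,\qquad|m_y(\varphi)|\le2\vartheta,\qquad|\varphi^\perp|_2\le C\vartheta r .
\end{equation}
We call $y$, $t/h_*$, $m_y(\varphi)/\vartheta$ and $\varphi^\perp/(\vartheta r)$ the \emph{normalized parameters}. Here the ellipses for nearby $y$ are identified by linear maps of the charts. Let $v_\pm$ be the small solutions of $\cM_\pm(v_\pm)=0$ in $D_y^\pm$ with boundary values $\varphi_\pm$.

\begin{Proposition}\label{p:neck}
There is an immersed annulus $S_y(\varphi)$, bounded by the graphs of $\varphi_\pm$ and depending smoothly on $(y,\varphi)$, with the following properties.
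\begin{itemize}
\item[(i)] It satisfies $\cC_y=0$, and $\delta\cA=\mu\cdot\delta\cC_y$ in its interior for some $\mu\in T_y\Sigma$. There are $\tau=(1+o(1))\kappa_yt$ and $z_0$ such that $\tau^{-1}(S_y(\varphi)-z_0e_3)$ is $o(1)$-close to $K_y$ in $C^2$ on compact sets. For $|\xi|\ge C|\tau|$, it consists of the graphs of
\begin{equation}\label{e:sheets}
z_0+\tau k_\pm(\xi/\tau)+v_\pm(\xi)-v_\pm(0)+O(\ell^{2.8}).
\end{equation}
\item[(ii)] The quantity $\cN_y(\varphi):=\cA(S_y(\varphi))-\sum_\pm\int_{D_y^\pm}f_\pm(\xi,v_\pm,\nabla v_\pm)$ satisfies
\[
|\cN_y-\tfrac12\kappa_yt^2|\le C_A\ell^4 .
\]
\item[(iii)] The first variation of $\cN_y$ is the conormal flux of $S_y(\varphi)$ minus that of the graphs of $v_\pm$. It has the form
\[
\delta\cN_y(\phi)=\partial_t\cN_y\,t_y(\phi)+\partial_m\cN_y\,m_y(\phi)+\sum_\pm\int g_\pm\phi_\pm\,d\sigma_y^\pm,
\]
where $g_\pm$ has zero mean and $|g_\pm|_1\le\ell^{2.7}$.
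\end{itemize}
The estimates in (ii) and (iii) also hold for the first and second derivatives with respect to the normalized parameters.
\end{Proposition}

\subsection{The reduced problem}
Let $X_N$ be the compact set of $x\in\Sigma^N$ with $\dist(x_i,x_j)\ge d$ for $i\ne j$. It is nonempty because $Nd^2\to0$. We abbreviate the subscript $x_i$ to $i$.

For $x\in X_N$ we consider pairs $u$ such that $u_\pm$ is continuous, and is $C^{2,\gamma}$ up to the boundary on each side of the curves $\partial D_i^\pm$. H\"older norms are understood piecewise, and $[u]:=\sup|u|+|\nabla u|_1$.

We introduce two cutoffs, which will be inactive at the end. Let $\chi$ be smooth and even, with values in $[0,1]$, equal to $1$ on $[A^{-1},A]$, and vanishing unless $(2A)^{-1}\le|\cdot|\le2A$. Set
\[
\widehat\cN_y:=\tfrac12\kappa_yt_y^2+\chi(t_y/h_*)\big(\cN_y-\tfrac12\kappa_yt_y^2\big).
\]
By Proposition \ref{p:neck}, $\widehat\cN_y=(\frac12+o(1))\kappa_yt_y^2$ for all values of $t_y$. Let $\psi$ be smooth and odd, zero on $[-Ah_*,Ah_*]$, convex on $[0,\infty)$, and of slope $r^{-2}$ beyond $(A+1)h_*$. Then
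\begin{equation}\label{e:psi}
0\le\psi(t)/t\le\psi'(t)\le r^{-2},\qquad|\psi(t)-r^{-2}t|\le(A+1)r^{-2}h_* .
\end{equation}
Let $\Psi(t):=\int_0^t\psi$. For weights $s=(s_0,\dots,s_N)\in[0,1]^{N+1}$ and $[u]<\vartheta$, define
\[
J_{x,s}(u):=\cA_0(u)-(1-s_0)\mathcal R(u)+\int_\Sigma\Psi(h)+\sum_{i=1}^Ns_i\widehat\cN_i(u).
\]
A \emph{solution} is a critical point of $J_{x,s}$ with $[u]<\vartheta$. We will maximize $J_{x,s}(u)$ over all $x\in X_N$ and all solutions with $s=(1,\dots,1)$.

\section{Proof of Theorem \ref{t:main}}

\subsection{A priori estimates}
Let $u$ be a solution, and put $t_i:=t_i(u)$. Then
\begin{equation}\label{e:EL}
L_\pm u_\pm=\pm P\mp\psi(h)\mp\sum_iq_i\sigma_i^\pm+\cE_\pm,\qquad q_i:=s_i\partial_t\widehat\cN_i=(1+o(1))s_i\kappa_it_i,
\end{equation}
where
\begin{equation}\label{e:err}
\cE_\pm=e_\pm+\Div Y_\pm,\qquad|e_\pm|_0+|Y_\pm|_1\le\ell^{1.05}.
\end{equation}
Indeed, $\mathcal R$ contributes $O(\vartheta^2)$ to $e_\pm$ and $Y_\pm$. A measure $g\sigma_i^\pm$ can be written as $e+\Div Y$, with support in $D_i^\pm$, where $|e|_0\le Cr^{-2}|\int g\,d\sigma_i^\pm|$ and $|Y|_1\le Cr^{-1}|g|_1$. Finally, $|\partial_m\widehat\cN_i|\le C_A\ell^4/\vartheta=C_A\ell^{3.1}$ and $|g_\pm|_1\le\ell^{2.7}$.

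\begin{Lemma}\label{l:apriori}
Fix $\delta>0$. For large $N$, every solution satisfies
\begin{gather}
[u]\le\ell^{0.98},\qquad\sup|h|+\sup_y|t_y(u)|\le\ell^{-\delta}h_*,\label{e:ap1}\\
\rho^{-2}\int_{B_\rho}\big|u_\pm-(u_\pm)_{B_\rho}\big|^2\le\ell^{-\delta}h_*^2\qquad\text{for all balls with }r\le\rho\le\ell,\label{e:ap2}\\
\sum_iq_it_i+\int_\Sigma\psi(h)h\le C\sup|h|+\ell^{2.02}.\label{e:ap3}
\end{gather}
\end{Lemma}

\begin{proof}
Fix a large $p$. Add $\pm r^{-2}h$ to both sides of \eqref{e:EL} and apply Lemma \ref{l:Lp}. By \eqref{e:psi} and \eqref{e:err}, the terms not involving $q_i$ contribute at most $C_{A,p}h_*/r$.

Write $\sigma_i^\pm$ as the normalized indicator function of $B_{d/3}(x_i)$ plus the divergence of a field of size $C/r$ supported in that ball. The indicator functions cancel in $T_++T_-$. Hence, by Morrey's inequality, the terms involving $q_i$ contribute at most
\[
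\frac{C_p}{\Lambda r}\Big(\sum_ir^2|t_i|^p\Big)^{1/p}\le\frac{C_p}\Lambda\big(r^{-1}\|h\|_{L^p}+\|\nabla u\|_{L^p}\big).
\]
This can be absorbed, and we obtain
\[
\|h\|_{L^p}+r\|u\|_{W^{1,p}}\le C_{A,p}h_* .
\]
On balls of radius comparable to $r$ we apply Morrey's inequality, and then the Schauder estimates for transmission problems. We lose only a factor $r^{-2/p}$, which gives \eqref{e:ap1}.

Adding the two equations, we find
\[
\sS m=-\tfrac12\sD h+\sum_iq_i(\sigma_i^--\sigma_i^+)+\cE_++\cE_- .
\]
The measure $\sigma_i^--\sigma_i^+$ annihilates affine functions in the chart at $x_i$. So its pairing with a function is controlled by the $L^1(B_{d/3}(x_i))$ norm of the coordinate Hessian. The first two terms on the right are therefore bounded by $C_{A,p}h_*$ in $W^{-2,p}$. Hence $m=m'+m''$, with
\[
\|m'\|_{L^p}\le C_{A,p}h_*,\qquad\|m''\|_{W^{1,p}}\le C_p\ell^{1.05}.
\]
For large $p$ this gives \eqref{e:ap2}. It also gives $\|u\|_{L^2}\le C\ell^{1.05}$. Testing \eqref{e:EL} with $u$, and using $Q(u)\ge-C\|u\|_{L^2}^2$, we obtain \eqref{e:ap3}.
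\end{proof}

\subsection{Nondegeneracy}
For a solution $u$ and a pair $\phi\in H^1$, set
\[
\cW(\phi):=\int_\Sigma\psi'(h)(\phi_+-\phi_-)^2+\sum_is_i\kappa_it_i(\phi)^2,\qquad\|\phi\|^2:=\|\phi\|_{H^1}^2+\cW(\phi).
\]

\begin{Lemma}\label{l:nondeg}
The Hessian of $J_{x,s}$ at a solution extends to $H^1$, and
\[
\|\phi\|\le C\sup_{\|\phi'\|\le1}\delta^2J_{x,s}(\phi,\phi').
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: We claim that $|\delta^2J_{x,s}(\phi,\phi)-Q(\phi)-\cW(\phi)|\le o(1)\|\phi\|^2$.} The term $\mathcal R$ contributes $O(\vartheta)\|\phi\|_{H^1}^2$. By Proposition \ref{p:neck}, the second derivatives of $\widehat\cN_i-\frac12\kappa_it_i^2$ are bounded by $C_A$ times the following quantities:
\[
\begin{array}{c|c|c|c|c|c}
\partial_t^2&\partial_t\partial_m&\partial_m^2&\partial_t\partial_\perp&\partial_m\partial_\perp&\partial_\perp^2\\\hline
\Lambda^{-2}&\ell^{1.1}&\ell^{2.2}&\ell^{0.7}&\ell^{1.8}&\ell^{0.79}
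\end{array}
\]
The last entry is the norm of a symmetric operator from $C^{2,\gamma}$ to $C^{1,\gamma}$, acting on functions of zero mean on two circles. Compose it with $|\partial|^{-1}$. The result is bounded on $C^{2,\gamma}$ and symmetric for the $\dot H^{1/2}$ product. By the Krein--Lax lemma \cite{L}, its $\dot H^{1/2}$ operator norm is at most its $C^{2,\gamma}$ operator norm. So all the entries are valid with $\phi^\perp$ measured in $\dot H^{1/2}$. By \eqref{e:trace},
\[
\sum_is_it_i(\phi)^2\le C\Lambda\|\phi\|^2,\quad\sum_im_i(\phi)^2\le C\Lambda\ell^{-2}\|\phi\|^2,\quad\sum_i\|\phi^\perp\|^2_{\dot H^{1/2}(\partial D_i)}\le C\|\phi\|^2 .
\]
The claim follows from the Cauchy--Schwarz inequality.

\emph{Step 2.} Suppose the lemma fails. Then there is a sequence with $\|\phi\|=1$ and $\delta^2J_{x,s}(\phi,\cdot)\to0$. We allow $A$ to vary along it, with $N\to\infty$ so fast that all terms $o(1)$ tend to zero. Let $\phi^\infty$ be a weak $H^1$ limit.

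Test \eqref{e:EL} with $\eta\phi$, where $\eta$ is a fixed smooth function. By \eqref{e:ap1} and \eqref{e:trace}, replacing $t_i(\eta\phi)$ by $\eta(x_i)t_i(\phi)$ produces a total error $o(1)$. By \eqref{e:psi} and \eqref{e:ap3}, we get
\[
\Big|\int_\Sigma P\eta(\phi_+-\phi_-)\Big|\le C_\eta\Big(\sum_iq_it_i+\int_\Sigma\psi(h)h\Big)^{1/2}\cW(\phi)^{1/2}+o(1)\to0 .
\]
Since $P\neq0$ almost everywhere, $\phi^\infty_+=\phi^\infty_-$.

For smooth $v$ we have $\cW((v,v))\le C_vNr^2\to0$. Testing the Hessian with $(v,v)$ therefore gives $\sS\phi_+^\infty=0$. So $\phi^\infty=0$ and $\phi\to0$ in $L^2$. But then Step 1 gives $\delta^2J_{x,s}(\phi,\phi)\ge c_0-o(1)$, a contradiction.
\end{proof}

In the piecewise H\"older spaces, the linearized equation is a standard transmission problem perturbed by a small operator and a compact one. It has index zero, so it is invertible by Lemma \ref{l:nondeg}. By \eqref{e:ap1}, solutions stay away from $\{[u]=\vartheta\}$, and by elliptic estimates they form a compact set. Consequently, \emph{every solution continues smoothly along every smooth path of weights.}

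For $s=0$, the equation reduces to $Bh+2\psi(h)=2P$. It is solved by minimizing the associated functional, which is coercive by G{\aa}rding's inequality and \eqref{e:psi}. In this case $\cE_\pm=0$, so the proof of \eqref{e:ap1} applies without assuming $[u]<\vartheta$. Thus solutions exist for all $x$ and $s$.

\subsection{Local energy}
For a solution $u$, put $H:=\max\{\sup|h|,h_*\}$. For concentric balls with an arbitrary center, put
\[
I(\rho):=\int_{B_\rho}\big(|\nabla u_+|^2+|\nabla u_-|^2+\psi(h)h\big)+\sum_{x_i\in B_\rho}q_it_i .
\]
All the terms are nonnegative.

\begin{Lemma}\label{l:hole}
Let $\rho_1:=\ell^{1.005}$. Then $I(\rho_1)\le CH^2/\Lambda$. Moreover, for each fixed $k$, on every ball of radius $kd$ we have
\begin{equation}\label{e:osc}
\osc u_\pm\le C_kH/\sqrt\Lambda .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\rho_0:=\ell^{1.002}$ and $\rho_1\le\rho\le\rho_0$. Choose a cutoff $\eta$ that equals $1$ on $B_\rho$, is supported in $B_{3\rho}$, is constant on each $B_{d/3}(x_i)$, and satisfies $|\nabla\eta|\le C/\rho$. Put
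\[
\omega:=\sum_iq_i\eta(x_i)^2+\int\psi(h)\eta^2,\qquad\epsilon:=\rho^2+\rho\ell^{1.05}\le2\ell^{2.004}.
\]
Testing one of the equations \eqref{e:EL} with $\eta^2$ gives
\begin{equation}\label{e:flux}
|\omega|\le C\int\eta|\nabla\eta||\nabla u|+C\epsilon .
\end{equation}
Now test with $\eta^2(u_\pm-c_\pm)$, where $c_\pm$ are the averages of $u_\pm$ over a common set, so that $|c_+-c_-|\le H$. We get
\begin{multline}\label{e:cacc}
c_0\int\eta^2|\nabla u|^2+\int\eta^2\psi(h)h+\sum_i\eta(x_i)^2q_it_i\\
\le C\int\eta|\nabla\eta||\nabla u||u-c|+H|\omega|+C\epsilon\Big(\|\eta\nabla u\|_{L^2}+\rho^{-1}\|u-c\|_{L^2(B_{3\rho})}\Big).
\end{multline}

First take $\rho=\rho_0$ and average over $B_{3\rho}$. Young's inequality, \eqref{e:flux} and \eqref{e:ap2} give $I(\rho_0)\le C\ell^{-\delta}H^2$, for any fixed $\delta>0$.

Next take $\rho\le\rho_0/3$ and average over $B_{3\rho}\setminus B_\rho$. With $\Delta:=I(3\rho)-I(\rho)$, Poincar\'e's inequality gives, for small $\delta$,
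\[
I(\rho)\le C\Delta+CH\sqrt\Delta+\ell^{0.003}H^2 .
\]
Set $I_j:=I(3^{-j}\rho_0)/H^2$. As long as $I_{j+1}\ge2\ell^{0.003}$, we obtain
\[
I_j-I_{j+1}\ge c_0\min\{I_{j+1},I_{j+1}^2\}.
\]
Hence $I_j\le1$ after at most $C\delta\Lambda$ steps. After $n$ further steps, $I_j\le C/n+2\ell^{0.003}$. There are at least $c_0\Lambda$ steps between $\rho_0$ and $\rho_1$, so a small choice of $\delta$ proves the first claim.

By \eqref{e:psi} we have $r^2\int_{B_{\rho_1}}\psi(h)^2\le I(\rho_1)$. Also $q_i^2\le I(\rho_1)$ for $x_i\in B_{\rho_1}$. Local estimates for \eqref{e:EL} at scale $r$ now give \eqref{e:osc}.
\end{proof}

\subsection{The size of the necks}\label{ss:size}
From now on $s=(1,\dots,1)$, and $(x,u)$ maximizes $J_{x,s}(u)$ among all solutions with $x\in X_N$. The maximum exists by compactness.

\begin{Proposition}\label{p:size}
We have $\sup|h|\le Ch_*$, and $c_0h_*\le|t_i|\le Ch_*$ for every $i$.
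\end{Proposition}

\begin{proof}
\emph{Step 1: Moving one neck.} Fix $i$. Decrease $s_i$ from $1$ to $0$, and continue $u$ to a solution $u^0$. This solution has no source on $\partial D_i^\pm$, so it remains a solution if $x_i$ is replaced by any $y$ with $\dist(y,x_j)\ge d$ for all $j\ne i$. We call such points $y$ \emph{admissible}.

Place the neck at $y$ and increase its weight $\varsigma$ from $0$ to $1$. This gives solutions $u^\varsigma$, and for $y=x_i$ we recover $u^1=u$. Along the path,
\[
\frac{d}{d\varsigma}J=\widehat\cN_y(u^\varsigma),\qquad\delta^2J(\partial_\varsigma u^\varsigma,\cdot)=-\delta\widehat\cN_y(u^\varsigma).
\]
By Proposition \ref{p:neck} and \eqref{e:trace}, the $H^{-1}$ norm of $\delta\widehat\cN_y(u^\varsigma)$ is at most $C|t_y(u^\varsigma)|/\sqrt\Lambda$. Lemma \ref{l:nondeg} and \eqref{e:trace} then give
\begin{equation}\label{e:gron}
|\partial_\varsigma t_{y'}(u^\varsigma)|\le C|t_y(u^\varsigma)|\qquad\text{for all }y'\in\Sigma .
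\end{equation}
Taking $y'=y$, we see that $|t_y(u^\varsigma)|$ is comparable to $|t_y(u^0)|$. So the increase of $J$ along the path is comparable to $t_y(u^0)^2/\Lambda$.

By maximality, $|t_y(u^0)|\le C|t_{x_i}(u^0)|$. Using \eqref{e:gron} along the path that leads back to $u$, we conclude that
\begin{equation}\label{e:move}
|t_y(u)|\le C|t_i|\qquad\text{for all admissible }y .
\end{equation}

\emph{Step 2: We claim that $\sup|h|\ge c_0H$.} We may assume $\sup|h|\le h_*$, so that $\psi(h)=0$ and $H=h_*$. Testing \eqref{e:EL} with $(P,-P)$ gives
\[
2\int_\Sigma P^2\le C\sum_i|q_i|+o(1)\le C\max_i|t_i|/h_*+o(1).
\]
By \eqref{e:osc}, $|t_i|\le\sup|h|+o(h_*)$, and the claim follows.

\emph{Step 3.} Let $y_0$ be a maximum point of $|h|$, and fix $k$. By \eqref{e:osc}, $|t_y(u)|\ge c_0H$ for all $y\in B_{2kd}(y_0)$. Each neck in this ball contributes at least $c_0H^2/\Lambda$ to the local energy. By Lemma \ref{l:hole}, there are at most $C$ such necks, with $C$ independent of $k$. For $k$ large, $B_{kd}(y_0)$ therefore contains an admissible point.

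By \eqref{e:move}, $|t_i|\ge c_0H$ for every $i$. Now \eqref{e:ap3} gives $NH^2/\Lambda\le CH$, that is, $H\le Ch_*$. The upper bound for $|t_i|$ follows from \eqref{e:osc}.
\end{proof}

The constants in Proposition \ref{p:size} do not depend on $A$. We now fix $A$ so large that $\sup|h|<Ah_*$ and $A^{-1}<|t_i|/h_*<A$ for all $i$. Both cutoffs are then inactive near $(x,u)$.

For configurations near $x$, pull back $u_\pm$ by diffeomorphisms of $\Sigma$ that identify the ellipses $D_i^\pm$. The functional becomes smooth in the positions. By the implicit function theorem, $u$ extends to a smooth family of solutions over a neighborhood of $x$.

\subsection{Separation}

\begin{Proposition}\label{p:sep}
We have $\dist(x_i,x_j)>d$ for all $i\neq j$.
\end{Proposition}

\begin{proof}
Suppose that $\dist(x_1,x_2)=d$. By Proposition \ref{p:size} and Lemma \ref{l:hole}, the ball $B_{\rho_1}(x_1)$ contains at most $C$ necks. Hence there is $\rho\in[2d,\Lambda^Cd]$ such that $B_{\Lambda\rho}(x_1)\setminus B_\rho(x_1)$ contains none.

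Let $\mathcal I$ be the set of indices of the necks in $B_\rho(x_1)$. For $i,j\in\mathcal I$, Poincar\'e's inequality on dyadic balls gives
\[
|t_i-t_j|\le C\big(I(\rho_1)\log(\rho/r)\big)^{1/2}=o(h_*).
\]
So the numbers $q_i$, $i\in\mathcal I$, have the same sign. Their absolute values are comparable to $\ell^2$.

Dilate this cluster about $x_1$. If $\xi_i$ are the normal coordinates of $x_i$ at $x_1$, the velocities are $\dot x_i=\xi_i$ for $i\in\mathcal I$. The configuration remains in $X_N$ for small positive times. We compute the derivative $\dot J$ of the critical value.

Since $u$ is critical, we may keep its pull-back fixed. The terms $\cN_i$ then contribute $O(\rho\Lambda\ell^4)$. The term $\cA_0$ undergoes an inner variation along fields $X_\pm$, which equal $\xi_i+O(\rho r)$ on $\partial D_i^\pm$. Away from these curves we have $\cM_\pm(u_\pm)=0$. So the inner variation reduces to the jumps of the stress tensor $f_\pm\mathrm{Id}-\partial_pf_\pm\otimes\nabla u_\pm$ across the curves.

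Up to a cubic error $O(\vartheta^3)$, minus the jump of the normal stress is the jump of the conormal flux times $\langle\nabla u_\pm\rangle$. Here $\langle\cdot\rangle$ denotes the average of the two traces. The jump of the flux is $(\pm q_i+O(\ell^{2.7}))\sigma_i^\pm$. Therefore
\begin{equation}\label{e:Jdot}
\dot J=\sum_\pm\sum_{i\in\mathcal I}\pm q_i\int\xi_i\cdot\langle\nabla u_\pm\rangle\,d\sigma_i^\pm+o(\ell^4).
\end{equation}

Fix $i\in\mathcal I$ and work in the chart at $x_i$. It differs from the chart at $x_1$ by a translation, up to relative errors $O(\Lambda\rho)$. Write
\[
u_\pm=\pm\sum_{j\in\mathcal I}q_j\Gamma_j^\pm+w_\pm,\qquad\Gamma_j^\pm:=\alpha_\pm\log\max\{|\xi-x_j|_\pm,r\}.
\]
By Lemma \ref{l:hole}, $\|\nabla w_\pm\|_{L^2(B_{\Lambda\rho/2})}\le C\ell^2\sqrt\Lambda$. In this ball $w_\pm$ is $a_\pm(x_i)$-harmonic, up to a bounded source, errors as in \eqref{e:err}, and the errors due to freezing the coefficients. Interior estimates give, on both sides of $\partial D_i^\pm$,
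\[
|\nabla w_\pm|\le\frac{C\ell^2}{\rho\sqrt\Lambda}+\ell^{1.005}=o(\ell^2/\rho).
\]
Thus $w_\pm$ contributes $o(\ell^4)$ to \eqref{e:Jdot}. The term $\Gamma_i^\pm$ contributes nothing, by symmetry. For $j\ne i$, the mean of $\nabla\Gamma_j^\pm$ with respect to $\sigma_i^\pm$ is its value at $x_i$. Moreover,
\[
\xi_i\cdot\nabla\Gamma_j^\pm(x_i)+\xi_j\cdot\nabla\Gamma_i^\pm(x_j)=\alpha_\pm+o(1).
\]
We conclude that
\[
\dot J=(\alpha_++\alpha_-)\sum_{i<j,\ i,j\in\mathcal I}q_iq_j+o(\ell^4)>0,
\]
which contradicts maximality.
\end{proof}

\subsection{Conclusion}
Let $S_N$ be the union of the graphs of $u_\pm$ over $\Sigma\setminus\bigcup_iD_i^\pm$ and the annuli $S_{x_i}(u)$. The cutoffs are inactive, so inside $D_i^\pm$ the function $u_\pm$ is the solution $v_\pm$ of Proposition \ref{p:neck}. Hence $J_{x,s}(u)=\cA(S_N)$.

By Proposition \ref{p:neck}(iii), criticality of $u$ says that the conormal fluxes of the annuli and of the outer graphs agree. By strict convexity of $f_\pm$, the normal derivatives agree as well. Elliptic regularity shows that $S_N$ is smooth, and
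\[
\delta\cA(S_N)=\sum_i\mu_i\cdot\delta\cC_{x_i}(S_N),
\]
where $\cC_{x_i}$ is evaluated on the $i$-th neck.

The same construction applies to configurations near $x$. Differentiating the constraints $\cC_{x_i}=0$ along such a family, we find
\[
\dot J=-\sum_i\mu_i\cdot(\partial_y\cC_y)(S_N)\big|_{y=x_i}\,\dot x_i .
\]
Moving the center of the chart is a translation to leading order. Hence $\partial_y\cC_y=-(\int\beta)(\mathrm{Id}+o(1))$, which is invertible. By Proposition \ref{p:sep}, $x$ is an interior maximum, so all the $\mu_i$ vanish. Thus $S_N$ has $H_F=c$.

By construction $S_N$ is connected and $\chi(S_N)=2\chi(\Sigma)-2N$. The varifold convergence and the growth of the curvature follow from \eqref{e:ap1} and Proposition \ref{p:neck}(i).

Finally, let $F$ be even and let $P$ have no zeros. Reversing the normal if necessary, we may assume $P>0$. Now $a_+=a_-=:a$, and the two families of ellipses coincide. Away from them,
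\[
-\Div(a\nabla h)=2P+O(\vartheta+\vartheta^2/r)>0 .
\]
So the minimum of $h$ is attained on some $\partial D_i$. There the jump of $a\nabla h\cdot n$ is nonnegative, and it equals $(2+o(1))q_i$ times the density of $\sigma_i$. Hence $t_i>0$. By \eqref{e:osc} and Proposition \ref{p:size}, $h\ge c_0h_*$ on $\Sigma$.

Thus the outer graphs are disjoint and every neck has $\tau>0$. The core of each neck is embedded, because $K_y$ is. By \eqref{e:sheets}, outside the core the distance between the two sheets of a neck is
\[
\tau(k_+-k_-)(\xi/\tau)+h(\xi)-h(0)+o(\tau).
\]
The difference $h(\xi)-h(0)$ is $o(\tau)$ for $|\xi|\le\sqrt{\tau r}$, by \eqref{e:ap1}. It is $O(\tau\sqrt\Lambda)$ everywhere, by \eqref{e:osc}. The first term is at least $c_0\tau$ outside the core, and at least $c_0\tau\Lambda$ for $|\xi|\ge\sqrt{\tau r}$. So the distance is positive, and $S_N$ is embedded. \qed

\section{Technical Propositions}\label{s:tech}

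\subsection{The anisotropic catenoid}
Fix $y$ and write $G:=F(y,\cdot)$. For a function $w$ on $\Sp$, let $b_w:=\nabla^2w+w\,\mathrm{Id}$. Hilbert's operator is
\[
\cD w:=\tr(\cof(b_G)\,b_w)=\Div(\cof(b_G)\nabla w)+\tr(b_G)\,w .
\]
It is self-adjoint and elliptic, and it annihilates linear functions.

\begin{proof}[Proof of Proposition \ref{p:cat}]
We use Hopf's index argument. Let $w$ be a nonlinear solution of $\cD w=0$ on a connected open set. Where $b_w\ne0$, this matrix is indefinite, so its positive eigenspace is a line field.

Consider a zero of $b_w$. After subtracting a linear function, $w$ vanishes there to a finite order $j\ge3$, by unique continuation. Its leading Taylor polynomial is harmonic for the frozen coefficients. Hence the zero is isolated and has index $1-j/2<0$. Since $\chi(\Sp)=2$, the kernel of $\cD$ on $\Sp$ consists only of linear functions.

The measure $\delta_{e_3}+\delta_{-e_3}$ annihilates linear functions. So we can solve
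\[
\cD w_G=-\delta_{e_3}-\delta_{-e_3}.
\]
Extend $w_G$ one-homogeneously. In the chart $\pm(-p,1)$, the equation for $w_G$ is $\cof(D^2_pG):D_p^2w_G=-\delta_0$. The usual expansion of a Green function gives
\begin{equation}\label{e:green}
w_G=-\tfrac12\alpha_\pm\log a_\pm(p,p)+\mathrm{const}+O(|p|\log|p|^{-1}),
\end{equation}
with the corresponding estimates for derivatives. The line field therefore has index $1$ at each pole. These indices already sum to $2$, so $b_{w_G}$ has no zeros.

It follows that $Dw_G:\Sp\setminus\{\pm e_3\}\to\R^3$ is an immersion, with normal $\nu$ and shape operator $b_{w_G}^{-1}$. Call it $K$. Its anisotropic mean curvature is
\[
\tr(b_Gb_{w_G}^{-1})=\cD w_G/\det b_{w_G}=0 .
\]
The same holds with $\tau w_G$ in place of $w_G$. Differentiating \eqref{e:green} gives \eqref{e:ends}. Adding a linear function to $w_G$ translates $K$. We normalize by $\int_K(\xi,z)\beta(\nu)=0$, which makes $K$ unique and smooth in $G$.

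If $G$ is even, join it linearly to the area integrand. The ends stay embedded and disjoint, uniformly along the path, and the standard catenoid is embedded. At a first self-contact, the maximum principle would make two sheets coincide; evenness allows us to ignore their orientations. By unique continuation the immersion would be a multiple covering, which \eqref{e:ends} excludes.
\end{proof}

\subsection{The linear problem}
The Jacobi operator of $K$ is $\cJ=\Div(b_G\nabla\,\cdot\,)+\tr(b_GA_K^2)$, where $A_K$ is the shape operator. Since $\tr(b_GA_K)=0$, we have $A_Kb_GA_K=|\det A_K|\cof b_G$. Hence, under the Gauss map,
\[
\cJ=|\det A_K|\,\cD .
\]

Let $K_R$ be $K$ with its ends truncated at $|\xi|_\pm=R$, and let $\varrho:=(1+|\xi|^2)^{1/2}$. We denote by $\|\cdot\|_k$ the supremum of the $C^{k,\gamma}$ norms computed at the local scale $\varrho$. The first variation of $\cC_y$ at $K$ is $w\mapsto\int_K\zeta w$, where $\zeta=(\zeta_1,\zeta_2)$ has compact support. Translating $K$ shows that $\int_K\zeta_i\nu_j=\delta_{ij}\int_K\beta$ for $i,j=1,2$.

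\begin{Lemma}\label{l:lin}
For large $R$, the problem
\[
\cJ w=g+\mu\cdot\zeta\ \text{ in }K_R,\qquad w=w_0\ \text{ on }\partial K_R,\qquad\int\zeta w=\omega
\]
has a unique solution $(w,\mu)$, and
\[
\|w\|_2+|\mu|\le C(\log R)^C\big(\|\varrho^2g\|_0+\|w_0\|_2+|\omega|\big).
\]
\end{Lemma}

\begin{proof}
Normalize the data to have norm one, and extend $g$ with support in $K_{2R}$. Its integral is $O(\log R)$. Choose $\mu$ so that the measure $(g+\mu\cdot\zeta)\,d\mathcal H^2$ annihilates $\nu_1$ and $\nu_2$. Push this measure to $\Sp$, and add a multiple of $\delta_{e_3}$ so that it also annihilates $\nu_3$. The Green operator of $\cD$ has a logarithmic kernel. It gives a solution of the differential equation on $K_R$ with norm $O(\log^2R)$.

We now correct the boundary values. Extend their parts of zero mean $a_\pm$-harmonically to the ends, and cut them off near the core. Per unit of data, these extensions are $O(\varrho/R)$. By \eqref{e:ends}, they produce an error $O(\varrho^{-2}R^{-1}\log R)$ in the equation.

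The two means are corrected by the Jacobi fields $\nu_3$ and $w_G$. Up to $O(R^{-1}\log R)$, their boundary values are the constants $\pm1$ and $\alpha_\pm\log R+O(1)$. Last, we correct $\int\zeta w$ by the Jacobi fields $\nu_1,\nu_2$, whose boundary values are $O(R^{-1})$.

This defines a right inverse of norm $C(\log R)^C$, up to an error of norm $CR^{-1}(\log R)^C$. A Neumann series removes the error. The problem has index zero, so the solution is unique.
\end{proof}

\subsection{Proof of Proposition \ref{p:neck}}
In this subsection constants may depend on $A$.

\emph{Step 1: The approximate solution.} The functions $v_\pm$ exist by the implicit function theorem, and $[v_\pm]\le C\vartheta$. They solve a constant coefficient equation with a bounded source plus the divergence of a field of size $O(\vartheta^2)$. So the mean value formula gives
\[
v_\pm(0)=\bar\varphi_\pm+O(r^2+r\vartheta^2)=\bar\varphi_\pm+O(r^2).
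\]
Define $\tau$, with $|\tau|$ comparable to $\ell^2$, and $z_0$ by
\[
z_0+\tau(\pm\alpha_\pm\log R+b_\pm)=v_\pm(0),\qquad R:=r/|\tau| .
\]
Then $\log R=\Lambda+O(1)$ and $\tau=\kappa_yt(1+O(\Lambda^{-1}))$.

Take $z_0e_3+\tau K_R$ and add $v_\pm(\xi)-v_\pm(0)$ to its ends, cut off in a fixed region at scale $|\tau|$. Outside this region, the sheets are the graphs of $v_\pm+d_\pm$, where
\[
d_\pm(\xi):=\tau\big(k_\pm(\xi/\tau)\mp\alpha_\pm\log R-b_\pm\big).
\]

\emph{Step 2: The exact solution.} Rescale by $\tau^{-1}$ about $z_0e_3$. We perturb the approximate solution by $w\mathbf n$, where $\mathbf n$ is a fixed transversal field that is vertical on the ends.

On the core, the approximate solution and the integrand are $O(\vartheta)$-close to $K$ and $G$. On the ends, we use $\cM_\pm(v_\pm)=0$ to write the residual as $\cM_\pm(v_\pm+d_\pm)-\cM_\pm(v_\pm)$. We compare it with the frozen equation, which $d_\pm$ solves exactly. The coefficients differ by $O(\vartheta)$ at the scale $\varrho$, and the lower order terms carry factors $|\tau|\varrho\le Cr$. Consequently:
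\begin{itemize}
\item the residual is $O(\vartheta\Lambda\varrho^{-2})$, and the errors in the boundary condition and in the constraint are $O(\vartheta)$;
\item the linearized problem differs by $O(\vartheta\Lambda)$ from that of Lemma \ref{l:lin}, in the norms used there;
\item the remaining terms are quadratically bounded in $(w,\mu)$ in the same norms.
\end{itemize}
By Lemma \ref{l:lin} and the contraction principle, there is a locally unique solution with $\|w\|_2+|\mu|\le\ell^{0.85}$. This proves (i).

\emph{Step 3: The flux.} The constraint $\cC_y=0$ does not involve $\varphi$. So the multiplier term drops out when $\cN_y$ is differentiated with respect to $\varphi$, and only the boundary fluxes remain.

Let $\tilde d_\pm$ be the difference between the sheets of $S_y(\varphi)$ and $v_\pm$. It vanishes on $\partial D_y^\pm$. In the rescaled variables, $(\tilde d_\pm-d_\pm)/\tau$ has norm $O(\ell^{0.85})$. The difference of the fluxes is
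\[
\big(\partial_pf_\pm(\xi,v_\pm,\nabla v_\pm+\nabla\tilde d_\pm)-\partial_pf_\pm(\xi,v_\pm,\nabla v_\pm)\big)\cdot n\,d\mathcal H^1=\pm\tau\big(1+O(\ell^{0.85})\big)\sigma_y^\pm,
\]
with the error measured in $|\cdot|_1$. This proves (iii).

\emph{Step 4: The energy.} The core $\{|\xi|\le C|\tau|\}$ contributes $O(\tau^2)$ to $\cN_y$. Outside it, expand $f_\pm$ about $v_\pm$.

Since $\cM_\pm(v_\pm)=0$, the linear term is the integral of $\tilde d_\pm\,\partial_pf_\pm\cdot n$ over the boundary of the core. There $\tilde d_\pm$ is a constant of size $O(|\tau|\Lambda)$ plus $O(|\tau|)$. The total flux of $\partial_pf_\pm$ through this curve is $O(\tau^2)$, again by the equation. So the linear term is $O(\tau^2)$.

By \eqref{e:ends}, the remaining terms equal
\[
\tfrac12\int a_\pm(y)(\nabla d_\pm,\nabla d_\pm)+O(\tau^2)=\tfrac12\alpha_\pm\tau^2\log R+O(\tau^2).
\]
Summing over the two sheets gives $\cN_y=\frac12\kappa_yt^2+O(\ell^4)$, which is (ii).

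\emph{Step 5: Derivatives.} Identify the domains $K_R$ for nearby parameters by a diffeomorphism that preserves the coordinates $\xi/r$ on the outer half of each end, up to the linear identification of the ellipses. The derivatives of $\tau/\ell^2$, $z_0/\vartheta$, $\nabla v_\pm/\vartheta$ and $(v_\pm(0)-\bar\varphi_\pm)/r^2$ with respect to the normalized parameters are bounded. Hence the three estimates of Step 2 also hold for these derivatives. Differentiating the fixed point equation gives the bound $C\ell^{0.85}$ for the derivatives of $(w,\mu)$. The expansions of Steps 3 and 4 can then be differentiated term by term, with the same bounds. \qed

\end{document}
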